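# On convergence of many-electron dynamics to the quantum Hall skyrmion equation with self-consistent Coulomb drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the strong-field limit of spin-½ electrons which fill the lowest Landau level and interact through the Coulomb potential of a layer of fixed thickness. In this regime the exchange energy of a spin texture and the electrostatic energy of its charge have the same size. We prove that the many-body Schrödinger dynamics converges to the full skyrmion model of Sondhi, Karlhede, Kivelson and Rezayi. This is a Landau–Lifshitz equation transported by the Hall drift that the topological charge of the solution itself generates. First, we prove a weak–strong principle for consistent approximations of this system. Next, we show that the exact quantum evolution is a consistent approximation. Finally, we construct admissible initial states for every smooth texture of any degree. No Hartree–Fock, mean-field or large-spin approximation is made.

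**Contents.** 1. Introduction · 2. Main results · 3. Weak–strong principle · 4. Convergence · 5. Conclusion

## 1 Introduction

Spin textures of a planar electron gas at filling factor one carry electric charge. We study the mathematical basis of the effective theory used to describe them. Let $t\in[0,t_*]$ and $y\in\mathbb R^2$. We write $\mathbf s(t,y)\in\mathbb S^2$ for the spin direction, $q$ for the excess charge density and $u$ for the drift velocity. With $\nabla^\perp=(-\partial_2,\partial_1)$, the model of Sondhi et al. [16] reads

$$
\left\{\begin{aligned}
&\partial_t\mathbf s+u\cdot\nabla\mathbf s=4\pi\rho_s\,\mathbf s\times\Delta\mathbf s,\\
&u=-\nabla^\perp(\Phi+W*q),\\
&q=\tfrac1{4\pi}\,\mathbf s\cdot(\partial_1\mathbf s\times\partial_2\mathbf s),
\end{aligned}\right.\tag{1.1}
$$

with $\mathbf s\to\mathbf s_\infty=(0,0,1)$ at infinity. It is the Hamiltonian flow of $\mathcal E[\mathbf s]+\int\Phi q$, where

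$$
\mathcal E[\mathbf s]=\frac{\rho_s}2\int|\nabla\mathbf s|^2+\frac12\|q\|_W^2,\qquad \langle f,g\rangle_W=\int f\,(W*g).
$$

We use $\hat f(l)=\int e^{-il\cdot y}f\,dy$. The external potential $\Phi$ is real, with $(1+|l|)^p\hat\Phi\in L^1$ for all $p$. The interaction has a radial transform $\hat W\in C^1(0,\infty)$ such that

$$
c\le r(1+r)\hat W(r)\le C,\qquad r|\hat W'|\le C\hat W,\qquad \lim_{r\to\infty}r^2\hat W=w_\infty,\qquad\lim_{r\to\infty}r^3\hat W'=-2w_\infty .\tag{1.2}
$$

The spin stiffness is $\rho_s=w_\infty/(32\pi^2)$.

The main example is the Coulomb interaction in a quantum well with transverse probability density $g\in L^2(\mathbb R)$:

$$
W(y)=\iint\frac{g(z)g(z')\,dz\,dz'}{\sqrt{|y|^2+|z-z'|^2}},\qquad \hat W(r)=2\int\frac{|\hat g(p)|^2}{r^2+p^2}\,dp,\qquad\rho_s=\frac{\|g\|_{L^2}^2}{8\pi}.
$$

The Rytova–Keldysh potential $\hat W=2\pi/(r(1+r))$ is another example.

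System (1.1) goes back to the field theories of Lee and Kane [8] and Sondhi et al. [16]; see also Stone [17]. Moon et al. [11] obtained the stiffness and the formula for $q$ by evaluating the microscopic Hamiltonian and density on slowly rotated ferromagnetic states. These arguments assume the form of the state, and do not show that the exact evolution keeps it.

On the rigorous side, Landau–Lifshitz equations were derived from quantum spin systems in mean-field and large-spin limits by Moser, Prets and Spitzer [12] and by Fröhlich, Knowles and Lenzmann [4]. Périce and Rougerie [13] derived a drift equation from the Hartree equation in a strong field. Golse and Paul [6] treated many-body Coulomb dynamics in a mean-field scaling, where exchange disappears. We know of no rigorous derivation of (1.1), in which exchange and the self-consistent field act together.

Our aim is to derive (1.1) from the Schrödinger equation, with $W$ fixed and the magnetic field tending to infinity. We borrow the following ideas.

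- The notion of consistent approximation comes from Feireisl et al. [3]. As in Li and She [9], the defect of a product is bounded by the energy defects of its two factors.
- Testing the spin equation with $\Delta\mathbf s$ follows Dumas and Sueur [2].
- The electrostatic energy is modulated as in Brenier [1] and Serfaty [14].
- A logarithmic loss is absorbed as in Yudovich [20].

The main points are these:

i) Consistent approximations of (1.1) converge to a classical solution with the same data, see Theorem 2.2.

ii) The exact many-electron dynamics is a consistent approximation. Its spin, charge and energy converge as long as the solution of (1.1) is smooth, see Theorem 2.3.

iii) Every smooth texture is attained by admissible initial states, see Proposition 2.4.

Section 2 contains the definitions and statements. Section 3 proves the weak–strong principle. Section 4 proves stability, consistency and convergence of the quantum dynamics, and constructs the initial states. Section 5 concludes.

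## 2 Main results

### 2.1 The many-electron problem

Let $\varepsilon\in(0,1]$ be the magnetic length and put $x=y/\varepsilon$. The lowest Landau level is $\mathfrak h=L^2(\mathbb R)$, with guiding centre $R=(R_1,R_2)$ and $[R_1,R_2]=i$. Put $k^\perp=(-k_2,k_1)$, $k\wedge k'=k^\perp\cdot k'$ and $\tau_k=e^{ik\cdot R}$. Then (cf. [5])

$$
\tau_k\tau_{k'}=e^{-ik\wedge k'/2}\tau_{k+k'},\qquad i[\tau_k,\tau_{k'}]=2\sin(k\wedge k'/2)\,\tau_{k+k'}.\tag{2.1}
$$

A Hilbert–Schmidt operator can be written $A=\frac1{2\pi}\int\hat A(k)\tau_k\,dk$, where $\hat A(k)=\operatorname{tr}(A\tau_{-k})$ and $\operatorname{tr}A^*B=\frac1{2\pi}\int\overline{\hat A}\hat B$. We call $A$ Schwartz if $\hat A$ is. The translate $A_x$ has transform $e^{-ik\cdot x}\hat A$.

Let $\Pi$ be the projection on the oscillator ground state, so that $\hat\Pi=e^{-|k|^2/4}$. A potential $f(y)$ projects to

$$
\operatorname{Op}f=\frac1{2\pi}\int f(\varepsilon x)\Pi_x\,dx=\frac1{(2\pi)^2}\int\hat f(l)e^{-\varepsilon^2|l|^2/4}\tau_{\varepsilon l}\,dl .
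$$

We represent the CAR algebra $\mathfrak A$ of $\mathfrak h\otimes\mathbb C^2$ on the Fock space $\mathcal H$ of spin-down electrons and spin-up holes over the filled spin-up level. Let $\mathbf N$ count these excitations. Let $\mathcal H_{\rm fin}$ consist of the vectors on which $\mathbf N$ has bounded support.

For trace class $A$, and Pauli matrices $\sigma$, define

$$
Q(A)=d\Gamma(A\otimes1)-\operatorname{tr}A,\qquad S(A)=d\Gamma(A\otimes\sigma),\qquad\mathring S(A)=S(A)-\mathbf s_\infty\operatorname{tr}A .
$$

Their norms are at most $C\|A\|_1$. On $\mathcal H_{\rm fin}$, $Q$ extends to bounded $A$ and $\mathring S$ extends to Hilbert–Schmidt $A$, with

$$
[Q(A),Q(B)]=Q([A,B]),\qquad[Q(A),\mathring S(B)]=\mathring S([A,B]).
$$

Put $Q_k=Q(\tau_k)$. The projected interaction, with neutralizing background, is

$$
H=\frac12\int w_\varepsilon(k)\,Q_k^*Q_k\,dk,\qquad w_\varepsilon(k)=(2\pi\varepsilon)^{-2}\hat W(|k|/\varepsilon)\,e^{-|k|^2/2}.
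$$

Normal ordering would only add a multiple of the conserved total charge. We consider

$$
i\varepsilon^2\partial_t\psi_\varepsilon=\big(H+Q(\operatorname{Op}\Phi)\big)\psi_\varepsilon,\qquad\psi_\varepsilon(0)\in\mathcal H_{\rm fin},\quad\|\psi_\varepsilon(0)\|=1.\tag{2.2}
$$

The generator commutes with $\mathbf N$ and is bounded on each of its eigenspaces. Writing $\langle\cdot\rangle$ for the expectation in $\psi_\varepsilon(t)$, we define the magnetization, excess charge and energy by

$$
\mathbf m_\varepsilon(y)=\langle S(\Pi_{y/\varepsilon})\rangle,\qquad n_\varepsilon(y)=\frac{\langle Q(\Pi_{y/\varepsilon})\rangle}{2\pi\varepsilon^2},\qquad E_\varepsilon=\langle H\rangle .\tag{2.3}
$$

They satisfy

$$
|\mathbf m_\varepsilon|\le1,\qquad\|n_\varepsilon\|_W^2\le2E_\varepsilon,\qquad\int(1-\mathbf s_\infty\cdot\mathbf m_\varepsilon)=2\pi\varepsilon^2\langle\mathbf N\rangle.
$$

### 2.2 Consistent approximation

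Let $\mathcal M$ be the class of $\mathbb S^2$-valued maps with $\mathbf s-\mathbf s_\infty\in C^1([0,t_*];H^p)$ for all $p$. A classical solution is an element of $\mathcal M$ which solves (1.1).

For any $\mathbf s\in\mathcal M$ we define $q$ and $u$ by the last two lines of (1.1). The functions $q$, $\partial_tq$ and their space derivatives are integrable. Hence $\varphi=\Phi+W*q$ has the same Fourier decay as $\Phi$.

Given $(\mathbf m,n,E)$, we set

$$
\begin{aligned}
&\mathcal X=E-\langle n,q\rangle_W+\tfrac12\|q\|_W^2,&&\mathcal F=\mathcal X+\rho_s\!\int\Delta\mathbf s\cdot\mathbf m+\tfrac{\rho_s}2\!\int|\nabla\mathbf s|^2,\\
&\mathcal L=\int(1-\mathbf s\cdot\mathbf m),&&\mathcal D=|\mathcal F|+\mathcal L .
\end{aligned}
$$

If $|\mathbf m|\le1$, then $\|\mathbf m-\mathbf s\|_{L^2}^2\le2\mathcal L$. The linearized spin current, the linearized stress and the error in the drift are

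$$
\begin{gathered}
\mathbf j_i=\mathbf s\times\partial_i\mathbf m+(\mathbf m-\mathbf s)\times\partial_i\mathbf s,\qquad
\Sigma_{ij}=\partial_i\mathbf s\cdot\partial_j\mathbf m+\partial_j\mathbf s\cdot\partial_i\mathbf m-\partial_i\mathbf s\cdot\partial_j\mathbf s,\\
v=-\nabla^\perp W*(n-q).
\end{gathered}
$$

Repeated indices are summed. Inside integrals, derivatives of $\mathbf m$ are moved to the smooth factors. By (1.2), $\|v\|_{L^2}\le C\|n-q\|_W$.

We write $X\doteq Y$ if, for every $\eta\in(0,\frac18]$ and all $t_1\le t_2$,

$$
\Big|\int_{t_1}^{t_2}(X-Y)\,dt\Big|\le C\int_{t_1}^{t_2}\big(|\log\eta|\,\mathcal D+\eta\big)\,dt+o(1).
$$

Here and below, $C$ does not depend on $\varepsilon$, $\eta$ or time. The term $o(1)$ tends to zero with $\varepsilon$, uniformly in time, for each fixed $\eta$.

**Definition 2.1 (Consistent approximation).** A family $(\mathbf m_\varepsilon,n_\varepsilon,E_\varepsilon)$ with $|\mathbf m_\varepsilon|\le1$ is a consistent approximation of (1.1) if the following holds for every $\mathbf s\in\mathcal M$.

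1. **Stability.** The quantities $E_\varepsilon$, $\|n_\varepsilon\|_W$ and $\int(1-\mathbf s_\infty\cdot\mathbf m_\varepsilon)$ are uniformly bounded. The last one is constant in time. Moreover
$$
\mathcal F\ge-C\mathcal L-o(1).\tag{2.4}
$$

2. **Consistency.**

   - *Balance of spin.* For every $\mathbf f\in\bigcap_pC^1([0,t_*];H^p(\mathbb R^2;\mathbb R^3))$,
$$
\frac d{dt}\int\mathbf f\cdot(\mathbf m-\mathbf s_\infty)\doteq\int(\partial_t\mathbf f+u\cdot\nabla\mathbf f)\cdot(\mathbf m-\mathbf s_\infty)+(v\cdot\nabla\mathbf f)\cdot(\mathbf s-\mathbf s_\infty)-4\pi\rho_s\,\partial_i\mathbf f\cdot\mathbf j_i .\tag{2.5}
$$
   - *Balance of energy.*
$$
\frac d{dt}\mathcal X\doteq-\rho_s\int\partial_iu_j\,\Sigma_{ij}-\langle n-q,\ \partial_tq+u\cdot\nabla q\rangle_W .\tag{2.6}
$$

### 2.3 Statements

**Theorem 2.2 (Weak–strong principle).** Let $\mathbf s$ be a classical solution of (1.1), and let $(\mathbf m_\varepsilon,n_\varepsilon,E_\varepsilon)$ be a consistent approximation. If $\mathcal L(0)\to0$ and $\limsup\mathcal F(0)\le0$, then $\sup_{[0,t_*]}\mathcal D\to0$.

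**Theorem 2.3 (Convergence of the many-electron dynamics).** Assume (1.2), and let $\mathbf s$ be a classical solution of (1.1) on $[0,t_*]$. Let $\psi_\varepsilon$ solve (2.2), and suppose that at $t=0$

$$
\int(1-\mathbf s\cdot\mathbf m_\varepsilon)\to0,\qquad n_\varepsilon\to q\ \text{ in }\mathcal S',\qquad\limsup E_\varepsilon\le\mathcal E[\mathbf s].\tag{2.7}
$$

Then, uniformly on $[0,t_*]$ and for every Schwartz function $f$,

$$
\int(1-\mathbf s\cdot\mathbf m_\varepsilon)\to0,\qquad\Big\|\Big(Q(\operatorname{Op}f)-\int fq\Big)\psi_\varepsilon\Big\|\to0,\qquad E_\varepsilon\to\mathcal E[\mathbf s].
$$

In particular, $\mathbf m_\varepsilon-\mathbf s\to0$ in $L^2$, and the electric charge converges in mean square to the Pontryagin density.

**Proposition 2.4 (Initial states).** For every $\mathbb S^2$-valued $\mathbf s$ with $\mathbf s-\mathbf s_\infty\in H^\infty$ there are unit vectors in $\mathcal H_{\rm fin}$ which satisfy (2.7).

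**Remark 2.5.**

(a) The classical solution is taken as given. Since $W$ gains two derivatives, the drift is as regular as $\mathbf s$. It therefore costs no derivative in the local theory of [10, 19], which we do not redo here.

(b) A uniform Zeeman term commutes with the generator in (2.2), and only adds a precession about $\mathbf s_\infty$.

(c) The projection on one Landau level and one subband is part of the model. The zero-thickness kernel $1/|y|$ does not satisfy (1.2). For that kernel the exchange energy exceeds the electrostatic energy by a factor of order $1/\varepsilon$.

## 3 Weak–strong principle

### 3.1 Relative energy inequality

Let $\mathbf s$ solve (1.1). Put $\lambda=4\pi\rho_s$ and $\boldsymbol\delta=\mathbf m-\mathbf s$. We have

$$
\partial_i(\mathbf j_i-\mathbf s\times\partial_i\mathbf s)=\mathbf s\times\Delta\boldsymbol\delta+\boldsymbol\delta\times\Delta\mathbf s.
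$$

Subtracting the weak form of (1.1) from (2.5) therefore gives

$$
\frac d{dt}\int\mathbf f\cdot\boldsymbol\delta\doteq\int\boldsymbol\delta\cdot\big(\partial_t\mathbf f+u\cdot\nabla\mathbf f+\lambda\Delta(\mathbf f\times\mathbf s)+\lambda\Delta\mathbf s\times\mathbf f\big)+\int(v\cdot\nabla\mathbf f)\cdot(\mathbf s-\mathbf s_\infty).\tag{3.1}
$$

First take $\mathbf f=\mathbf s-\mathbf s_\infty$. The bracket vanishes by (1.1), and the last integral vanishes because $\operatorname{div}v=0$. Moreover

$$
\mathcal L=\int(1-\mathbf s_\infty\cdot\mathbf m)-\int(1-\mathbf s_\infty\cdot\mathbf s)-\int\mathbf f\cdot\boldsymbol\delta,
$$

and the first two integrals are constant in time. Hence $\frac d{dt}\mathcal L\doteq0$.

Next take $\mathbf f=\Delta\mathbf s$. The bracket equals $u\cdot\nabla\Delta\mathbf s-\Delta(u\cdot\nabla\mathbf s)$. Integration by parts gives

$$
\frac d{dt}\int\Delta\mathbf s\cdot\boldsymbol\delta\doteq\int\partial_iu_j\,(\Sigma_{ij}-\partial_i\mathbf s\cdot\partial_j\mathbf s)-\int(v\cdot\nabla\mathbf s)\cdot\Delta\mathbf s .\tag{3.2}
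$$

The classical solution satisfies

$$
\frac d{dt}\,\frac12\int|\nabla\mathbf s|^2=-\int\partial_iu_j\,\partial_i\mathbf s\cdot\partial_j\mathbf s,\qquad
\partial_tq+u\cdot\nabla q=\rho_s\big[\partial_2(\Delta\mathbf s\cdot\partial_1\mathbf s)-\partial_1(\Delta\mathbf s\cdot\partial_2\mathbf s)\big].\tag{3.3}
$$

The second identity follows from

$$
4\pi\,\partial_tq=\partial_1\big(\mathbf s\cdot(\partial_t\mathbf s\times\partial_2\mathbf s)\big)+\partial_2\big(\mathbf s\cdot(\partial_1\mathbf s\times\partial_t\mathbf s)\big).
$$

It shows that

$$
-\langle n-q,\ \partial_tq+u\cdot\nabla q\rangle_W=\rho_s\int(v\cdot\nabla\mathbf s)\cdot\Delta\mathbf s .\tag{3.4}
$$

Now write $\mathcal F=\mathcal X-\frac{\rho_s}2\int|\nabla\mathbf s|^2+\rho_s\int\Delta\mathbf s\cdot\boldsymbol\delta$, and combine (2.6) with (3.2)–(3.4). All explicit terms cancel, so $\frac d{dt}\mathcal F\doteq0$.

By (2.4) there is $C_0$ such that $\mathcal G=\mathcal F+C_0\mathcal L$ satisfies $\mathcal D\le\mathcal G+o(1)$. We arrive at the relative energy inequality

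$$
\mathcal D(t_2)\le\mathcal G(t_1)+C\int_{t_1}^{t_2}\big(|\log\eta|\,\mathcal D+\eta\big)\,dt+o(1).\tag{3.5}
$$

### 3.2 Proof of Theorem 2.2

Suppose that $\limsup\mathcal G(t_1)\le0$; this holds for $t_1=0$. Gronwall's lemma and (3.5) give

$$
\limsup_{\varepsilon\to0}\ \sup_{[t_1,t_1+t_0]}\mathcal D\le C\eta^{1-Ct_0}.
$$

Choose $t_0=1/(2C)$ and let $\eta\to0$. Then $\mathcal D\to0$ uniformly on $[t_1,t_1+t_0]$, and so does $\mathcal G$. Finitely many such steps cover $[0,t_*]$. ∎

## 4 Convergence

We show that (2.3) is a consistent approximation. Throughout, $\mathbf s\in\mathcal M$ is arbitrary and $\psi=\psi_\varepsilon(t)$. We assume that $E_\varepsilon(0)$ and $\varepsilon^2\langle\mathbf N\rangle$ are bounded, which follows from (2.7).

### 4.1 Preliminaries

Let $\chi$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Put $G_\varepsilon=e^{\varepsilon^2\Delta/4}$ and

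$$
w(k)=\frac{w_\infty e^{-|k|^2/2}}{4\pi^2|k|^2}.
$$

By (1.2),

$$
\frac{c\,e^{-|k|^2/2}}{1+|k|^2}\le w_\varepsilon\le Cw,\qquad\int|k|^2w\,dk=16\pi\rho_s .\tag{4.1}
$$

Also $w_\varepsilon/w\to1$ uniformly on $\{|k|\ge\eta\}$, and in $C^1$ on compact subsets of $\mathbb R^2\setminus\{0\}$.

We record three elementary facts. First, Plancherel's theorem gives

$$
\int\|Q(A_x)\psi\|^2dx=\int|\hat A(k)|^2\|Q_k\psi\|^2dk .\tag{4.2}
$$

Second, $\|\operatorname{Op}g\|_{HS}=(2\pi)^{-1/2}\varepsilon^{-1}\|G_\varepsilon g\|_{L^2}$. If $g\in H^\infty$ and $f$ has the Fourier decay of $\Phi$, then (2.1), Taylor's formula and Young's inequality give

$$
\Big\|\operatorname{Op}f\operatorname{Op}g-\operatorname{Op}\Big(fg-\tfrac{\varepsilon^2}2\nabla f\cdot\nabla g+\tfrac{i\varepsilon^2}2\nabla^\perp f\cdot\nabla g\Big)\Big\|_{HS}\le C\varepsilon^3 .\tag{4.3}
$$

Third, the one-body density matrix of $\psi$ differs from that of the filled level by at most $\langle\mathbf N\rangle^{1/2}$ in Hilbert–Schmidt norm. Hence $|\langle\mathring S(A)\rangle|\le C\varepsilon^{-1}\|A\|_{HS}$. There is also a function $\mathbf g$, bounded in $L^2$ and independent of $A$, such that

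$$
y\mapsto\langle\mathring S(A_{y/\varepsilon})\rangle\quad\text{has Fourier transform}\quad\hat A(-\varepsilon l)\,\hat{\mathbf g}(l).\tag{4.4}
$$

The energy controls more than the weight $w_\varepsilon$ suggests.

**Lemma 4.1.** $\displaystyle\int e^{-|k|^2/4}\|Q_k\psi\|^2dk\le CE_\varepsilon$.

*Proof.* Bounded $k$ are covered by (4.1). For $|p|\ge3$ put

$$
k_\pm=\frac p2\pm\frac{\pi p^\perp}{|p|^2},\qquad r=\frac{c_0}{|p|}.
$$

Then $k_-\wedge k_+=\pi$. If $c_0$ is small, $\sin(k\wedge k'/2)\ge\frac12$ on $B(k_-,2r)\times B(k_+,2r)$.

Define $\hat A_\pm(k)=\chi((k-k_\pm)/r)$. Then $A_\pm=\tau_{k_\pm/2}A_0\tau_{k_\pm/2}$, where $\hat A_0=\chi(k/r)$. We have $A_0=\int\kappa(x)\Pi_x\,dx$ with $\hat\kappa=\chi(k/r)e^{|k|^2/4}$, and $\|\kappa\|_{L^1}\le C$. Thus $\|A_\pm\|_1\le C$.

By (2.1), $B=i[A_-,A_+]$ satisfies $\hat B\ge cr^2$ on $B(p,r)$. On the other hand,

$$
\|Q(B_x)\psi\|\le C\|Q((A_-)_x)\psi\|+C\|Q((A_+)_x)\psi\| .
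$$

On the supports of $\hat A_\pm$ we have $|k|^2\le|p|^2/4+C$. So (4.1) and (4.2) yield

$$
\int_{B(p,r)}\|Q_k\psi\|^2dk\le C|p|^6e^{|p|^2/8}E_\varepsilon.
$$

Summing over a covering by such balls proves the lemma. ∎

We now subtract the expected charge. Put

$$
z_k=\big(Q_k-\hat q(-k/\varepsilon)\big)\psi,\qquad H^q=\frac12\int w_\varepsilon\,\big(Q_k-\hat q(-k/\varepsilon)\big)^*\big(Q_k-\hat q(-k/\varepsilon)\big)\,dk .
$$

Note that $\int\|z_k-Q_k\psi\|^2dk=O(\varepsilon^2)$. Up to a scalar, the generator in (2.2) equals

$$
H^q+Q(\operatorname{Op}\varphi_\varepsilon),\qquad\varphi_\varepsilon=\Phi+G_\varepsilon W*q.\tag{4.5}
$$

Moreover $\langle H^q\rangle=\mathcal X+o(1)$ as long as $E_\varepsilon$ is bounded.

### 4.2 Stability

**The energy identity.** For a radial weight $p$, put $k_\pm=k\pm\varepsilon l/2$ and

$$
\begin{gathered}
b_p(k,l)=\varepsilon^{-2}\sin(\varepsilon\,l\wedge k/2)\,\big(p(k_-)-p(k_+)\big),\\
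\mathcal S[p]=\frac1{(2\pi)^2}\operatorname{Re}\iint\hat\varphi_\varepsilon(l)\,e^{-\varepsilon^2|l|^2/4}\,b_p(k,l)\,\langle z_{k_-},z_{k_+}\rangle\,dk\,dl .
\end{gathered}
$$

By (4.5),

$$
\frac d{dt}\langle H^q\rangle=\operatorname{Re}\int w_\varepsilon\Big\langle z_k,\ \varepsilon^{-2}Q\big(i[\operatorname{Op}\varphi_\varepsilon,\tau_k]\big)\psi-\partial_t\hat q(-k/\varepsilon)\psi\Big\rangle dk .
$$

Expand the commutator by (2.1), and write $Q_{k+\varepsilon l}\psi=z_{k+\varepsilon l}+\hat q(-k/\varepsilon-l)\psi$. The part quadratic in $z$ is $\mathcal S[w_\varepsilon]$, after symmetrization under $l\to-l$.

In the remaining part put $k=\varepsilon l'$. The scalar multiplying $\psi$ converges in $L^2(\hat W\,dl')$ to minus the transform of $\partial_tq+u\cdot\nabla q$ at $-l'$. Thus, as long as $E_\varepsilon$ is bounded,

$$
\frac d{dt}\langle H^q\rangle=\mathcal S[w_\varepsilon]-\langle n-q,\ \partial_tq+u\cdot\nabla q\rangle_W+o(1).\tag{4.6}
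$$

If $q=0$, the last two terms are absent.

**Lemma 4.2.** Let $I=\int(w_\varepsilon+e^{-|k|^2/4})\|z_k\|^2dk$.

(i) If $p\in C^1$ and $|k||\nabla p|\le\theta e^{-2|k|^2/5}$, then $|\mathcal S[p]|\le C\theta I$.

(ii) If $p=\chi(k/r)w_\varepsilon$ with $r\le\frac14$, then

$$
|\mathcal S[p]|\le C\int_{|k|\le3r}w_\varepsilon\|z_k\|^2dk+\frac{C\varepsilon}r\,I .
$$

*Proof.* For every $k'$ on the segment $[k_-,k_+]$ we have $l\wedge k=l\wedge k'$.

(i) It follows that $|b_p|\le\frac12|l|^2\sup_{k'}|k'||\nabla p(k')|$. Also $|k_-|^2+|k_+|^2\le3|k'|^2+2\varepsilon^2|l|^2$. Hence

$$
e^{-\varepsilon^2|l|^2/4}|b_p|\le\theta|l|^2e^{-(|k_-|^2+|k_+|^2)/8}.
$$

Apply the Cauchy–Schwarz inequality in $k$.

(ii) Let $a\le b$ be the two numbers $|k_\pm|$, so that $b-a\le\varepsilon|l|$. Put $V(a)=\varepsilon^{-2}\hat W(a/\varepsilon)$. By (1.2),

$$
V(b)\le CV(a)\le C(b/a)^2V(b),\qquad p\le CV,\qquad|p'(a)|\le CV(a)/a .
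$$

We start from $|b_p|\le\varepsilon^{-1}|l|\,a\,|p(a)-p(b)|$. If $b\le2a$, we use the bound on $p'$. If $b>2a$, we use $b\le2\varepsilon|l|$ and $aV(a)^{1/2}\le CbV(b)^{1/2}$. In both cases

$$
|b_p|\le C|l|^2V(a)^{1/2}V(b)^{1/2},
$$

and $b_p=0$ unless $a\le2r$.

If $\varepsilon|l|\le r$, then $b\le3r$, which gives the first term. Otherwise $1\le\varepsilon|l|/r$ and $e^{-\varepsilon^2|l|^2/4}\le Ce^{-(a^2+b^2)/8}$, which gives the second. ∎

**Uniform bounds.** Take $\mathbf s\equiv\mathbf s_\infty$ in (4.6), and split $w_\varepsilon$ with the cutoff $\chi(4k)$. Lemmas 4.1 and 4.2 give $|\frac d{dt}E_\varepsilon|\le CE_\varepsilon$. So $E_\varepsilon$ is bounded on $[0,t_*]$, and so is $I$ for every $\mathbf s\in\mathcal M$.

**Local equilibrium.** For $M\in\mathbb S^2$, let $\omega_M$ be the state of $\mathfrak A$ in which every orbital holds one electron with spin $M$. Wick's rule gives $\omega_M(S(A))=M\operatorname{tr}A$ and

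$$
\omega_M\big(S^a(A)S^b(B)\big)=M^aM^b\operatorname{tr}A\operatorname{tr}B+\operatorname{tr}(AB)\big(\delta^{ab}-M^aM^b+i\epsilon^{abc}M^c\big).\tag{4.7}
$$

We write $O_x$ for the translate of $O\in\mathfrak A$.

**Lemma 4.3.** Let $O(y)\in\mathfrak A$ be self-adjoint and continuous in $(t,y)$. Assume that $\int_{|y|>Y}\|O(y)\|\,dy\to0$ as $Y\to\infty$, uniformly in $t$. Suppose that

$$
|\omega_M(O(y))|\le\alpha|M-\mathbf s(y)|^2+\gamma(y)\quad\text{for all }M,
$$

with $\gamma\ge0$ continuous. Then

$$
\int|\langle O(y)_{y/\varepsilon}\rangle|\,dy\le2\alpha\mathcal L+\int\gamma+o(1).
$$

*Proof.* Let $E_{ab}$ be the matrix units of the oscillator basis, and put

$$
Z_j=\sum_{a,b\le j}Q(E_{ab})^*Q(E_{ab}).
$$

Consider a state $\omega$ with $\omega(Z_j)=0$ for all $j$. The terms with $a=b$ show that each orbital is singly occupied. On such states, for $a\ne b$, the operator $Q(E_{ab})^*Q(E_{ab})$ is one minus the transposition of the spins $a$ and $b$. So $\omega$ is a state of infinitely many spins in which every transposition has expectation one. By the theorem of Størmer and Hudson–Moody [7, 18], such a state is a mixture of pure product states. Thus $\omega$ is a mixture of the $\omega_M$.

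Let $\mathcal C\subset\mathfrak A$ be a compact set of self-adjoint elements with $\omega_M(O)\le0$ for all $M$, and let $\theta>0$. Then there is $j$ such that $O\le\theta+jZ_j$ on $\mathcal C$. Otherwise, a weak-∗ limit of violating states would contradict the previous paragraph.

Apply this to

$$
\pm O(y)-2\alpha\big(1-\mathbf s(y)\cdot S(\Pi)\big)-\gamma(y),\qquad|y|\le Y.
$$

Each $\hat E_{ab}$ is a polynomial times $e^{-|k|^2/4}$. So (4.2) and Lemma 4.1 give $\int\langle(Z_j)_{y/\varepsilon}\rangle dy\le C_j\varepsilon^2$. Let $\varepsilon\to0$, then $\theta\to0$, then $Y\to\infty$. ∎

**The short-range part.** Let $\zeta=1-\chi(k/\eta)$. Define the self-adjoint Schwartz operator $T$ by $\hat T=\zeta\sqrt w$.

For Schwartz $A$, put $A^j=i[A,R_j]$. Its transform is $-ik_j^\perp\hat A$, so $\operatorname{tr}A^j=0$. Put $|A|^2=\sum_j\|A^j\|_{HS}^2$. By (4.1),

$$
\operatorname{tr}(T^iT^j)=\big(4\rho_s+O(\eta^2)\big)\delta_{ij}.\tag{4.8}
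$$

With $\mathbf a_j=-\frac12\mathbf s\times\partial_j\mathbf s$, define in $L^2(\mathbb R^2;\mathcal H)$

$$
\Theta_A(y)=\varepsilon^{-1}Q(A_{y/\varepsilon})\psi,\qquad\bar\Theta_A(y)=\mathbf a_j(y)\cdot S(A^j_{y/\varepsilon})\psi,\qquad\Theta'_A=\Theta_A-\bar\Theta_A .
$$

Here $\bar\Theta_A$ is the value that $\Theta_A$ takes, to leading order, in a slowly rotated ferromagnet.

Below, $A$ is either $T$, or is given by $\hat A=\mu\hat T$ with $\mu\in C_c^\infty$ real and even. For such $A$, $\|\Theta_A\|$ is bounded. By (4.7) and Lemma 4.3, $\|\bar\Theta_A\|^2\le C|A|^2+o(1)$.

**Lemma 4.4 (Spin current).** Let $B$ be Schwartz, self-adjoint and traceless. Let $\mathbf h$ be continuous in time with values in $H^\infty$. Then

$$
\int\mathbf h\cdot\operatorname{Re}\langle\Theta_A,S(B_{y/\varepsilon})\psi\rangle=-\frac12\operatorname{tr}(A^jB)\int\mathbf h\cdot\mathbf j_j+O\Big(\|B\|_{HS}\big(\|\Theta_A'\|\mathcal L^{1/2}+|A|\mathcal L\big)\Big)+o(1).
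$$

*Proof.* Write $S(B)=i\,\mathbf s\times S(B)+Y$.

The first summand produces a commutator:

$$
\operatorname{Re}\langle\Theta_A,\ i\,\mathbf s\times S(B_{y/\varepsilon})\psi\rangle=\frac1{2\varepsilon}\,\mathbf s\times\big\langle S\big((i[A,B])_{y/\varepsilon}\big)\big\rangle .
$$

Now $\operatorname{tr}(i[A,B]\tau_k)=-ik_j\operatorname{tr}(A^jB)+O(|k|^2)$. By (4.4), the right-hand side above is therefore $-\frac12\operatorname{tr}(A^jB)\,\mathbf s\times\partial_j\mathbf m+O(\varepsilon)$ in $H^{-2}$.

For the second summand, note that the spinor with direction $\mathbf s$ is an eigenvector of each component of $\sigma-i\,\mathbf s\times\sigma$. Hence

$$
\omega_M(Y^{a*}Y^a)\le C\|B\|_{HS}^2|M-\mathbf s|^2.
$$

Lemma 4.3 and the Cauchy–Schwarz inequality give

$$
\Big|\int\mathbf h\cdot\langle\Theta_A',Y_{y/\varepsilon}\psi\rangle\Big|\le C\|B\|_{HS}\|\Theta_A'\|\mathcal L^{1/2}+o(1).
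$$

It remains to pair $Y$ with $\bar\Theta_A$. By (4.7),

$$
\operatorname{Re}\,\omega_M\big((\mathbf a_j\cdot S(A^j))\,Y\big)=\operatorname{tr}(A^jB)\big[(1-\mathbf s\cdot M)\mathbf a_j-(\mathbf a_j\cdot M)M\big].
$$

The bracket equals $-\frac12(M-\mathbf s)\times\partial_j\mathbf s+O(|\nabla\mathbf s||M-\mathbf s|^2)$. Its leading term is the value of $\omega_M$ on $-\frac12(S(\Pi)-\mathbf s)\times\partial_j\mathbf s$. Lemma 4.3, applied to the difference, gives the remaining part of $\mathbf j_j$. ∎

**Lemma 4.5 (Stress).** Let $\hat A=\mu\hat T$, where $\mu\equiv1$ is allowed. Then $\|\Theta_A'\|\le\|\mu\|_\infty\|\Theta_T'\|+o(1)$. If $\beta$ is smooth with bounded derivatives, then

$$
\begin{aligned}
\int\beta\operatorname{Re}\langle\Theta_T,\Theta_A\rangle={}&\int\beta\operatorname{Re}\langle\Theta_T',\Theta_A'\rangle+\frac14\operatorname{tr}(T^iA^j)\int\beta\,\Sigma_{ij}\\
&+O\Big(\|\mu\|_\infty\big(\|\Theta_T'\|\mathcal L^{1/2}+\mathcal L\big)\Big)+o(1).
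\end{aligned}
$$

*Proof.* For $\mu\in C_c^\infty$ we have $A=\int\kappa(x)T_x\,dx$ with $\hat\kappa=\mu$. Hence

$$
\Theta_A(y)=\int\kappa(x)\,\Theta_T(y+\varepsilon x)\,dx.
$$

The same holds for $\bar\Theta$ up to $o(1)$, because translations are continuous on $\mathbf a_j\in L^2$. Plancherel's theorem gives the first claim.

For the second claim, write

$$
\langle\Theta_T,\Theta_A\rangle=\langle\Theta_T',\Theta_A'\rangle+\langle\Theta_T,\bar\Theta_A\rangle+\langle\bar\Theta_T,\Theta_A\rangle-\langle\bar\Theta_T,\bar\Theta_A\rangle .
$$

The matrix $\operatorname{tr}(T^iA^j)$ is real and symmetric. Apply Lemma 4.4 to the two middle terms, with $\mathbf h=\beta\mathbf a_j$, and use

$$
-2\,\mathbf a_j\cdot\mathbf j_i=\partial_j\mathbf s\cdot\partial_i\mathbf m-(1-\mathbf s\cdot\mathbf m)\,\partial_i\mathbf s\cdot\partial_j\mathbf s .
$$

For the last term, (4.7) gives the value

$$
\operatorname{tr}(T^iA^j)\big(\tfrac14\partial_i\mathbf s\cdot\partial_j\mathbf s-(\mathbf a_i\cdot M)(\mathbf a_j\cdot M)\big).
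$$

Since $\mathbf a_i\cdot M=\mathbf a_i\cdot(M-\mathbf s)$, Lemma 4.3 applies. ∎

**Theorem 4.6 (Stability).** Put

$$
K_L=\frac12\int(1-\zeta^2)\,w_\varepsilon\|z_k\|^2dk,\qquad K=K_L+\frac12\|\Theta_T'\|^2.
$$

Then

$$
0\le K\le2\mathcal F+C(\mathcal L+\eta^2)+o(1).\tag{4.9}
$$

In particular, the stability conditions of Definition 2.1 hold.

*Proof.* We have $\mathcal X=K_L+\frac12\|\Theta_T\|^2+o(1)$. Lemma 4.5 with $\mu=\beta=1$, together with (4.8), gives

$$
K=\mathcal F+O(K^{1/2}\mathcal L^{1/2}+\mathcal L+\eta^2)+o(1).
$$

Young's inequality yields (4.9). Since $\eta$ is arbitrary, (2.4) follows. The required bounds were proved above, and $\mathbf N$ is conserved. ∎

### 4.3 Consistency

**Theorem 4.7 (Consistency).** The quantities (2.3) satisfy (2.5) and (2.6).

*Proof.* By (4.9), errors of size $|\log\eta|\,(K+\mathcal L+\eta^2)$ are admissible.

**Step 1: the spin equation.** Write $\mathring S(\operatorname{Op}\mathbf f)=\sum_a\mathring S^a(\operatorname{Op}f^a)$. Then $\int\mathbf f\cdot(\mathbf m-\mathbf s_\infty)=2\pi\varepsilon^2\langle\mathring S(\operatorname{Op}\mathbf f)\rangle$. By (4.5), the time derivative of this quantity is

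$$
\int\partial_t\mathbf f\cdot(\mathbf m-\mathbf s_\infty)+2\pi\big\langle\mathring S(i[\operatorname{Op}\varphi_\varepsilon,\operatorname{Op}\mathbf f])\big\rangle+2\pi\operatorname{Re}\int w_\varepsilon\big\langle z_k,\mathring S(i[\tau_k,\operatorname{Op}\mathbf f])\psi\big\rangle dk.\tag{4.10}
$$

By (4.3), the second term is $\int(u\cdot\nabla\mathbf f)\cdot(\mathbf m-\mathbf s_\infty)+o(1)$.

For the third term, (2.1) gives $i[\tau_k,\operatorname{Op}\mathbf f]=-i\varepsilon k_j^\perp F_k^j$, where

$$
F_k^j=\frac1{(2\pi)^2}\int\widehat{\partial_j\mathbf f}(l)\,e^{-\varepsilon^2|l|^2/4}\operatorname{sinc}(\varepsilon k\wedge l/2)\,\tau_{k+\varepsilon l}\,dl .
$$

We claim that, for every Schwartz operator $B$,

$$
\frac1{2\pi}\int\hat B(k)e^{-ik\cdot y/\varepsilon}\,\mathring S(F_k^j)\psi\,dk=\partial_j\mathbf f(y)\cdot\mathring S(B_{y/\varepsilon})\psi+o(1)\quad\text{in }L^2(\mathbb R^2;\mathcal H).\tag{4.11}
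$$

To see this, substitute $k'=k+\varepsilon l$. The argument of $\mathring S$ becomes the translate by $y/\varepsilon$ of

$$
\frac1{(2\pi)^2}\int\widehat{\partial_j\mathbf f}(l)\,e^{il\cdot y}B^{(\varepsilon l)}\,dl,\qquad
\widehat{B^{(p)}}(k')=e^{-|p|^2/4}\operatorname{sinc}(k'\wedge p/2)\,\hat B(k'-p).
$$

As $p\to0$, $B^{(p)}\to B$ in the Schwartz topology, and its seminorms grow at most polynomially in $p$. The Hilbert norm $\|(1+|R|^2)\,\cdot\,\|_{HS}$ dominates the trace norm. Plancherel's theorem in this norm and dominated convergence prove (4.11).

We now split $w_\varepsilon=\zeta^2w_\varepsilon+(1-\zeta^2)w_\varepsilon$ in the third term of (4.10).

**Step 2: exchange.** In the first part we may replace $\zeta^2w_\varepsilon$ by $\hat T^2$, and $z_k$ by $Q_k\psi$, at the cost $o(1)$. Use (4.11) with $B=T^j$, then Lemma 4.4 and (4.8). This part equals

$$
2\pi\int\partial_j\mathbf f\cdot\operatorname{Re}\langle\Theta_T,S(T^j_{y/\varepsilon})\psi\rangle+o(1)=-4\pi\rho_s\int\partial_j\mathbf f\cdot\mathbf j_j+O(K+\mathcal L+\eta^2)+o(1).
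$$

**Step 3: self-consistent drift.** The second part is supported in $|k|\le2\eta$. Use (4.11) with $B=D$, where $\hat D=\chi(k/2\eta)$. Then $\hat D=1$ on this support, $\operatorname{tr}D=1$ and $\operatorname{tr}D^2\le C\eta^2$.

Up to $o(1)$, the right-hand side of (4.11) is $h_j\psi+X_j$, where

$$
h_j=\partial_j\mathbf f\cdot(\mathbf s-\mathbf s_\infty),\qquad X_j=\partial_j\mathbf f\cdot\big(S(D_{y/\varepsilon})-\mathbf s\big)\psi .
$$

By (4.7) and Lemma 4.3, $\|X_j\|^2\le C(\mathcal L+\eta^2)+o(1)$. Since $|k|^2w_\varepsilon\le C$, Plancherel's theorem bounds the contribution of $X_j$ by $CK_L^{1/2}\|X_j\|$. This is admissible.

With $k=\varepsilon l$, the contribution of $h_j\psi$ is

$$
\frac1{(2\pi)^2}\operatorname{Re}\int\big(1-\zeta^2(\varepsilon l)\big)\,e^{-\varepsilon^2|l|^2/2}\,\hat W(l)\,\langle z_{\varepsilon l},\psi\rangle\,(-il_j^\perp)\,\hat h_j(-l)\,dl .
$$

Here $e^{-\varepsilon^2|l|^2/4}\langle z_{\varepsilon l},\psi\rangle=\hat n-\widehat{G_\varepsilon q}$, and $\hat v_j=-il_j^\perp\hat W(\hat n-\hat q)$. So this contribution is $\int v_jh_j+o(1)$. This proves (2.5).

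**Step 4: the energy equation.** By (4.6), it suffices to show that

$$
\mathcal S[w_\varepsilon]=-\rho_s\int\partial_iu_j\Sigma_{ij}+O\big(|\log\eta|(K+\mathcal L)+\eta^2\big)+o(1).\tag{4.12}
$$

Put $\Lambda^2=20|\log\eta|$ and $\xi=(1-\chi(k/2\eta))\chi(k/\Lambda)$. Decompose

$$
w_\varepsilon=\chi(k/2\eta)\,w_\varepsilon+\xi w+\xi(w_\varepsilon-w)+(1-\chi(k/\Lambda))\,w_\varepsilon .
$$

By Lemma 4.2(i), the third weight contributes $o(1)$. The fourth contributes $O(e^{-\Lambda^2/10})=O(\eta^2)$.

For the first weight, let $\hat A=\chi(k/6\eta)\hat T$, so that $|A|^2\le C\eta^2$. Lemmas 4.2(ii) and 4.5 bound its contribution by

$$
C\big(K_L+\|\Theta_A\|^2\big)+o(1)\le C(K+\eta^2)+o(1).
$$

It remains to treat $p=\xi w$, on whose support $\hat T^2=w$. Put $\mu_{ij}=k_j\partial_ip/w$ and $\hat A_{ij}=\mu_{ij}\hat T$. Then $\|\mu_{ij}\|_\infty\le C\Lambda^2$. We claim that

$$
\mathcal S[p]=-\frac12\int\partial_iu_j\operatorname{Re}\langle\Theta_T,\Theta_{A_{ij}}\rangle+o(1).\tag{4.13}
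$$

Indeed, $k_j\widehat{\partial_iu_j}(l)=l_i(l\wedge k)\hat\varphi(l)$. Up to $o(1)$, the right-hand side of (4.13) is therefore the double integral defining $\mathcal S[p]$, with $\hat\varphi_\varepsilon e^{-\varepsilon^2|l|^2/4}b_p$ replaced by

$$
-\tfrac12\hat\varphi(l)\,(l\wedge k)\,l_i\,\hat T(k_-)\,(\partial_ip/\hat T)(k_+).
$$

For $\varepsilon|l|\le\eta$, both kernels are supported in a fixed ball in $k$. By Taylor's formula they differ there by $\varepsilon$ times an integrable function of $l$. The region $\varepsilon|l|>\eta$ contributes $o(1)$ to both integrals, by the decay of $\hat\varphi$. This proves (4.13).

Now apply Lemma 4.5. Let $c_p=\frac1{4\pi}\int|k|^2p=4\rho_s+O(\eta^2)$. Integration by parts gives

$$
\operatorname{tr}(T^aA_{ij}^b)=\frac1{2\pi}\int k_a^\perp k_b^\perp k_j\,\partial_ip\,dk=-c_p\big(\delta_{ij}\delta_{ab}+\epsilon_{ia}\epsilon_{jb}+\epsilon_{ib}\epsilon_{ja}\big).
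$$

Since $\operatorname{div}u=0$ and $\Sigma$ is symmetric, contraction with $\partial_iu_j\Sigma_{ab}$ gives $2c_p\,\partial_iu_j\Sigma_{ij}$. This proves (4.12), and hence (2.6). ∎

### 4.4 Proof of Theorem 2.3

By Theorems 4.6 and 4.7, the family (2.3) is a consistent approximation. Since $\|n_\varepsilon\|_W$ is bounded, (2.7) gives $\langle n_\varepsilon,q\rangle_W\to\|q\|_W^2$ at $t=0$. Thus $\mathcal L(0)\to0$ and $\limsup\mathcal F(0)\le0$.

Theorem 2.2 gives $\mathcal L\to0$ and $\mathcal F\to0$ uniformly in time. By (4.9), $K_L\le C\eta^2+o(1)$.

For a Schwartz function $f$,

$$
\Big(Q(\operatorname{Op}f)-\int fq\Big)\psi=\frac1{(2\pi)^2}\int\hat f(l)\,e^{-\varepsilon^2|l|^2/4}z_{\varepsilon l}\,dl+o(1).
$$

The region $|l|\le\eta/\varepsilon$ contributes at most $C\big(\int|\hat f|^2/\hat W\big)^{1/2}K_L^{1/2}$. The rest is $o(1)$, because $\langle H^q\rangle$ is bounded. Letting $\eta\to0$ proves the convergence of the charge.

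It follows that $\langle n_\varepsilon,q\rangle_W\to\|q\|_W^2$ uniformly in time. Together with $\mathcal F,\mathcal L\to0$, this gives $E_\varepsilon\to\mathcal E[\mathbf s]$. ∎

### 4.5 Example: Slater determinants

*Proof of Proposition 2.4.* Let $A=\frac12(1+\operatorname{Op}\mathbf s\cdot\sigma)$, so that $0\le A\le1$. Let $P$ be its spectral projection on $(\frac12,1]$, and put $\tilde{\mathbf s}=\mathbf s-\mathbf s_\infty$.

**The projection.** By (4.3),

$$
A-A^2=\varepsilon^2\operatorname{Op}\big(\tfrac18|\nabla\mathbf s|^2+\pi q\,\mathbf s\cdot\sigma\big)+O(\varepsilon^3)\quad\text{in Hilbert–Schmidt norm}.
$$

Also $A-A^2\ge0$, and

$$
\operatorname{tr}(A-A^2)=\frac{\|\tilde{\mathbf s}\|_{L^2}^2-\|G_\varepsilon\tilde{\mathbf s}\|_{L^2}^2}{4\pi\varepsilon^2}\le C.
$$

By the functional calculus,

$$
|P-A|\le2(A-A^2),\qquad|P-A-(2A-1)(A-A^2)|\le C(A-A^2)^2.
$$

Hence $\|P-A\|_1\le C$ and $\|P-A\|_{HS}\le C\varepsilon$. Using (4.3) once more, the partial trace over spin satisfies

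$$
Z:=\operatorname{tr}_{\mathbb C^2}(P-A)=2\pi\varepsilon^2\operatorname{Op}q+O(\varepsilon^2)\quad\text{in Hilbert–Schmidt norm}.\tag{4.14}
$$

The projection $P$ differs from that of the filled level by a Hilbert–Schmidt operator. By the Shale–Stinespring theorem [15], the quasi-free state with one-body matrix $P$ is therefore given by a unit vector $\psi\in\mathcal H$.

**The magnetization.** We have $\mathbf m=G_\varepsilon^2\mathbf s+O(\varepsilon^2)$ in $L^1$. So $\int(1-\mathbf s\cdot\mathbf m)\to0$.

**The charge.** Since $\operatorname{tr}_{\mathbb C^2}A=1$, Wick's rule gives

$$
\langle Q_k\rangle=\operatorname{tr}(\tau_kZ),\qquad\|Q_k\psi\|^2=|\langle Q_k\rangle|^2+\|(1-P)\tau_kP\|_{HS}^2 .
$$

By (4.14), $\hat n\to\hat q$ in $L^2$. Also $|\hat n|\le\|Z\|_1\le C$. Since $\hat W$ is locally integrable and bounded away from the origin, $\|n-q\|_W\to0$. So the first term contributes $\frac12\|q\|_W^2+o(1)$ to the energy.

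**The exchange energy.** Since $w_\varepsilon$ is even, the second term contributes

$$
\frac14\int w_\varepsilon\|[\tau_k,P]\|_{HS}^2\,dk.
$$

Here $P$ may be replaced by $A$, because $\|P-A\|_{HS}^2\int w_\varepsilon=O\big(\varepsilon^2(1+|\log\varepsilon|)\big)$. Conjugation by $\tau_k$ translates symbols by $\pm\varepsilon k^\perp$, so

$$
\|[\tau_k,A]\|_{HS}^2\le\frac1{4\pi}\|k^\perp\cdot\nabla\mathbf s\|_{L^2}^2.
$$

By (4.1), the contribution is at most $\frac{\rho_s}2\int|\nabla\mathbf s|^2+o(1)$.

Thus (2.7) holds for $\psi$. It still holds after projecting on $\{\mathbf N\le N_\varepsilon\}$, with $N_\varepsilon$ large enough, and normalizing. ∎

## 5 Conclusion

We have derived the full skyrmion system (1.1) from the Schrödinger equation of a filled Landau level, for the Coulomb interaction in a layer of fixed thickness. One pair potential produces both effects in the limit. Its short-distance singularity gives the stiffness, and its macroscopic profile gives the drift generated by the topological charge.

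The quantum evolution satisfies the balance laws of (1.1) up to defects which are controlled, with a logarithmic loss, by the relative energy. The weak–strong principle then removes these defects on the whole lifespan of a classical solution. Rates of convergence, fractional fillings and the slower Coulomb-driven motion in a layer of zero thickness are not treated here.

## References

1. Y. Brenier, Convergence of the Vlasov–Poisson system to the incompressible Euler equations, *Comm. Partial Differential Equations* 25 (2000).
2. E. Dumas, F. Sueur, On the weak solutions to the Maxwell–Landau–Lifshitz equations and to the Hall–magneto–hydrodynamic equations, *Comm. Math. Phys.* 330 (2014).
3. E. Feireisl, M. Lukáčová-Medviďová, H. Mizerová, B. She, *Numerical Analysis of Compressible Fluid Flows*, Springer, 2021.
4. J. Fröhlich, A. Knowles, E. Lenzmann, Semi-classical dynamics in quantum spin systems, *Lett. Math. Phys.* 82 (2007).
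5. S. M. Girvin, A. H. MacDonald, P. M. Platzman, Magneto-roton theory of collective excitations in the fractional quantum Hall effect, *Phys. Rev. B* 33 (1986).
6. F. Golse, T. Paul, Mean-field and classical limit for the N-body quantum dynamics with Coulomb interaction, *Comm. Pure Appl. Math.* 75 (2022).
7. R. L. Hudson, G. R. Moody, Locally normal symmetric states and an analogue of de Finetti's theorem, *Z. Wahrsch. Verw. Gebiete* 33 (1976).
8. D.-H. Lee, C. L. Kane, Boson-vortex-skyrmion duality, spin-singlet fractional quantum Hall effect, and spin-1/2 anyon superconductivity, *Phys. Rev. Lett.* 64 (1990).
9. Y. Li, B. She, On convergence of numerical solutions for the compressible MHD system with exactly divergence-free magnetic field, arXiv preprint, 2021.
10. H. McGahagan, An approximation scheme for Schrödinger maps, *Comm. Partial Differential Equations* 32 (2007).
11. K. Moon, H. Mori, K. Yang, S. M. Girvin, A. H. MacDonald, L. Zheng, D. Yoshioka, S.-C. Zhang, Spontaneous interlayer coherence in double-layer quantum Hall systems: charged vortices and Kosterlitz–Thouless phase transitions, *Phys. Rev. B* 51 (1995).
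12. M. Moser, A. Prets, W. L. Spitzer, Time evolution of spin waves, *Phys. Rev. Lett.* 83 (1999).
13. D. Périce, N. Rougerie, Gyrokinetic limit of the 2D Hartree equation in a large magnetic field, arXiv preprint, 2024.
14. S. Serfaty, Mean field limit for Coulomb-type flows, *Duke Math. J.* 169 (2020).
15. D. Shale, W. F. Stinespring, Spinor representations of infinite orthogonal groups, *J. Math. Mech.* 14 (1965).
16. S. L. Sondhi, A. Karlhede, S. A. Kivelson, E. H. Rezayi, Skyrmions and the crossover from the integer to fractional quantum Hall effect at small Zeeman energies, *Phys. Rev. B* 47 (1993).
17. M. Stone, Magnus force on skyrmions in ferromagnets and quantum Hall systems, *Phys. Rev. B* 53 (1996).
18. E. Størmer, Symmetric states of infinite tensor products of C\*-algebras, *J. Funct. Anal.* 3 (1969).
19. P.-L. Sulem, C. Sulem, C. Bardos, On the continuous limit for a system of classical spins, *Comm. Math. Phys.* 107 (1986).
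20. V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, *Zh. Vychisl. Mat. Mat. Fiz.* 3 (1963).
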